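\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\bp{{\mathbf p}}
\def\Ric{{\rm Ric}}
\def\Vol{{\rm Vol}}
\def\dbar{\bar\partial}
\def\ddbar{\sqrt{-1}\,\partial\bar\partial}
\def\reg{M_\infty^{\rm reg}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\title{Heat kernels, K-stability and K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

In this paper, we give a short proof of the Yau-Tian-Donaldson conjecture for Fano manifolds. The main new step is a direct proof of the partial $C^0$-estimate by the linear heat equation. It is carried out on a single smooth manifold, without Gromov-Hausdorff limits or tangent cones.

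The theorem to be proved is due to Chen-Donaldson-Sun \cite{CDS} and Tian \cite{T15}. Its converse was established in \cite{T97} and \cite{Berman}.

\begin{theo}
\label{th:main}
Every Fano manifold $M$ which is K-stable with respect to $K_M^{-1}$ carries a K\"ahler-Einstein metric.
\end{theo}

We take K-stability in the original sense of \cite{T97}, recalled in Definition \ref{defi:K}. Thus only degenerations with normal limit are tested, no uniformity is assumed, and $M$ may have holomorphic vector fields.\footnote{In the presence of such fields, the condition is now usually called K-polystability.}

The known proofs are of two kinds. Those of the first kind deform a metric and study its limit. This is done through conic metrics in \cite{CDS}, \cite{T15}, along Aubin's path by Datar-Sz\'ekelyhidi \cite{DaSz}, and along the K\"ahler-Ricci flow by Chen-Sun-Wang \cite{CSW}. They all rest on the Cheeger-Colding structure theory or on its analogue for the flow. Those of the second kind first prove existence under uniform stability, as in the work of Berman-Boucksom-Jonsson \cite{BBJ}, C. Li \cite{Li22} and K. Zhang \cite{Zh}.\footnote{See \cite{Tru} for the recent extension of the uniform statement to general polarizations.} To reach Theorem \ref{th:main}, they then need the finite generation theorem of Liu-Xu-Zhuang \cite{LXZ}, which rests on the minimal model program and the boundedness of complements. We use neither of these bodies of work.

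We follow the program proposed by Tian. Fix a K\"ahler form $\alpha\in 2\pi c_1(M)$ and consider Aubin's equations
\begin{equation}
\label{eq:path}
\Ric(\omega)\,=\,\mu\,\omega\,+\,(1-\mu)\,\alpha,\qquad \omega\in 2\pi c_1(M).
\end{equation}
The set of $\mu\in[0,1)$ for which \eqref{eq:path} is solvable contains $0$ and is open (\cite{Yau}, \cite{Au}). The problem is to pass to the limit as $\mu$ increases.

If $L$ is a Hermitian holomorphic line bundle with curvature form $\omega$ and $\{S_a\}$ is an $L^2$-orthonormal basis of $H^0(M,L^\ell)$, put
$$\rho_{\omega,\ell}\,=\,\sum_a |S_a|^2.$$
The partial $C^0$-estimate is a uniform lower bound for this function.

\begin{theo}
\label{th:partial}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, where $\omega$ is the curvature form of a Hermitian holomorphic line bundle $L$. Assume that $\Ric(\omega)\ge 0$ and that all unit balls have volume at least $v>0$. Then there is an integer $\ell_0=\ell_0(n,v)$ such that for every positive multiple $\ell$ of $\ell_0$,
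$$\rho_{\omega,\ell}\,\ge\, c(n,v,\ell)\,>\,0.$$
\end{theo}

This statement is known. Donaldson-Sun \cite{DS} proved the estimate under two-sided Ricci bounds, Sz\'ekelyhidi \cite{Sz} along \eqref{eq:path}, Chen-Wang \cite{CW} for $L=K_M^{-1}$, and Liu-Sz\'ekelyhidi \cite{LS} under any lower Ricci bound. In these works a peak section is built on a tangent cone and then moved to the manifold.

Our peak section at a point $x$ is simply the heat kernel of $L^k$ with pole at $x$. Three facts make this work. The monotonicity of entropy selects a time. A lower bound for the heat kernel of the unit circle bundle selects a power $k$. A Bochner identity then shows that, for these choices, the heat kernel of $L^k$ is almost holomorphic. To our knowledge this argument is new.\footnote{Its ingredients have a history. The entropy of the linear heat equation was studied by Ni \cite{Ni}, following Perelman, and is used to select almost conical scales in \cite{CJN}. Heat kernels (\cite{Bo}, \cite{DLM}) and the circle bundle (\cite{Ze}) are standard tools for the asymptotics of the Bergman kernel of a fixed metric.} It involves no compactness argument, so its constants are effective.

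From Theorem \ref{th:partial} we deduce the following, again without metric geometry.

\begin{theo}
\label{th:limit}
Let $\alpha$ be the Fubini-Study form fixed in Section \ref{sec:conv}, and let $\omega_i$ solve \eqref{eq:path} with parameters $\mu_i\to\mu\in(0,1]$. After passing to a subsequence, there are an integer $\ell$, as large as we wish, and embeddings $M_i\subset\CC P^N$ of $M$ by bases of $H^0(M,K_M^{-\ell})$ such that $M_i$ converge in the Hilbert scheme to a normal variety $M_\infty$. Moreover, $\omega_i$ converge smoothly to a K\"ahler metric on a dense Zariski open subset of $M_\infty$.
\end{theo}

The remaining steps follow the outline of \cite{CDS} and \cite{DaSz}, the latter being the closest earlier proof. One shows that a stabilizer is reductive, reaches $M_\infty$ by a one-parameter subgroup, and computes the Futaki invariant. We make two simplifications here. First, we record $\alpha$ by a tuple of linear forms. The limit is then a point of a projective variety, and the approximation of currents by divisors in \cite{DaSz} is not needed. Second, we prove reductivity by Matsushima's eigenfunction argument, in place of the uniqueness theorems of \cite{Bern} and \cite{BBEGZ}.

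Besides \cite{Yau} and \cite{Au}, the results we quote are classical heat kernel and $L^2$ estimates, two regularity theorems for the complex Monge-Amp\`ere equation on smooth spaces, and basic facts on Hilbert schemes and reductive groups. They are stated where they are used.

The paper is arranged as follows. Section \ref{sec:heat} contains the three facts on the heat flow, and Section \ref{sec:partial} combines them to prove Theorem \ref{th:partial}. Theorem \ref{th:limit} is proved in Section \ref{sec:conv}, reductivity in Section \ref{sec:mats}, and Theorem \ref{th:main} in Section \ref{sec:proof}. The appendix proves a standard lemma from invariant theory.

\section{Heat flow on line bundles}
\label{sec:heat}

In this section and the next, $(M,\omega,L)$ is as in Theorem \ref{th:partial}. Constants depend only on $n$ and $v$ unless otherwise indicated.

We denote by $g$ the Riemannian metric of $\omega=\sqrt{-1}\,g_{a\bar b}\,dz_a\wedge d\bar z_b$. Integrals are taken against $\omega^n/n!$ unless a volume form is displayed, and $\|\cdot\|$ is the $L^2$-norm. On functions, sections and forms alike, we put $\Delta=-\frac12\nabla^*\nabla$. On functions this is $g^{a\bar b}\partial_a\partial_{\bar b}$. Since $[\nabla_a,\nabla_{\bar b}]=k\,g_{a\bar b}$ on $L^k$, every smooth section $s$ of $L^k$ satisfies $-\Delta s=\dbar^*\dbar s+\frac{nk}{2}s$ and the Weitzenb\"ock formulas
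\begin{equation}
\label{eq:weitz}
\dbar\Delta s=(\Delta-\tfrac12\Ric-k)\,\dbar s,\qquad
\nabla^{1,0}\Delta s=(\Delta-\tfrac12\Ric+k)\,\nabla^{1,0}s,
\end{equation}
as well as the Bochner-Kodaira identity
\begin{equation}
\label{eq:BK}
\|\dbar^*\dbar s\|^2\,=\,\|\nabla^{0,1}\dbar s\|^2+\int_M\Ric(\dbar s,\dbar s)+k\,\|\dbar s\|^2 .
\end{equation}
So for $k\ge1$ the non-zero eigenvalues of $\dbar^*\dbar$ are at least $k$. If $\Pi$ denotes the orthogonal projection onto holomorphic sections, this gives H\"ormander's estimate
\begin{equation}
\label{eq:horm}
\|s-\Pi s\|^2\,\le\, k^{-1}\,\|\dbar s\|^2 .
\end{equation}

Let $H_t(x,y)$ be the kernel of $e^{t\Delta}$ on functions. We will use four classical facts.

\vskip 0.1in
\noindent
${\bf H}_1$ (Li-Yau \cite{LY}, with volume comparison). There is an $A=A(n,v)\ge 1$ such that $H_t\le A\,t^{-n}$ for $0<t\le1$.

\vskip 0.1in
\noindent
${\bf H}_2$ (Cheeger-Yau \cite{CY}). We have $H_t(x,y)\ge(2\pi t)^{-n}e^{-d(x,y)^2/2t}$. Also, on any closed Riemannian manifold of dimension $2n+1$ with $\Ric\ge-1$, the heat kernel at time $1$ is at least $c(n)>0$ on the diagonal.

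\vskip 0.1in
\noindent
${\bf H}_3$ (Hamilton \cite{Ha}). If $\partial_tu=\Delta u$ and $0<u\le A'$ on $M\times[0,\tau]$, then $\tau\,|\nabla\log u|^2\le2\log(A'/u)$ at time $\tau$.

\vskip 0.1in
\noindent
${\bf H}_4$ (Kato's inequality). If $\zeta$ is a time-dependent section of a Hermitian bundle with unitary connection and $Q\ge0$ is a Hermitian endomorphism, then $(\partial_t-\Delta)|\zeta|\le|(\partial_t-\Delta+Q)\zeta|$ weakly. In particular, the heat kernel of $L^k$ is bounded in norm by $H_t$.
\vskip 0.1in

Now fix $x\in M$. We write
$$H=H_t(x,\cdot),\qquad u=\log H,\qquad E=t\,\nabla^2u+g .$$
The tensor $E$ vanishes on Euclidean space. Our first lemma finds a time up to which it is small on average.

\begin{lemm}
\label{lemm:time}
For any $\epsilon>0$ and $b\in(0,1]$, there is a $T\in[e^{-C/\epsilon}\,b,\,b]$ such that
\begin{equation}
\label{eq:good}
\int_0^T\!\!\int_M|E|^2H\,dt\,\le\,\epsilon\,T .
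\end{equation}
\end{lemm}

\begin{proof}
Put ${\cal N}(t)=-\int uH$ and $I(t)=\int|\nabla u|^2H$. Integration by parts and the Bochner formula give
$${\cal N}'=\tfrac12 I,\qquad \int({\rm tr}\,\nabla^2u)\,H=-I,\qquad
I'=-\int\left(|\nabla^2u|^2+\Ric(\nabla u,\nabla u)\right)H .$$
Hence $I'\le-I^2/2n$, which implies $\delta(t):=2n-tI(t)\in[0,2n]$. Moreover,
$$\int|E|^2H\,\le\,-t^2I'-2tI+2n\,=\,(t\,\delta)' ,$$
so the left side of \eqref{eq:good} is at most $T\delta(T)$.

By Laplacian comparison, $\int d(x,\cdot)^2H\le 2nt$. Thus ${\bf H}_1$ and ${\bf H}_2$ yield
$$-\log A\,\le\,{\cal N}(t)-n\log t\,\le\, n\log(2\pi e)\qquad(0<t\le1).$$
The derivative of the middle term is $-\delta/2t$. Therefore $\int_0^1\delta\,dt/t\le C$, and $\delta(T)\le\epsilon$ for some $T$ in the stated interval.
\end{proof}

For $k\in\ZZ$, let $Z_k(t)$ be the value at $(x,x)$ of the kernel of $e^{t\Delta}$ on $L^k$. By the eigenfunction expansion, $Z_k$ is positive and log-convex. We have $Z_k=Z_{-k}$ by conjugation, and $Z_k(t)\le A\,t^{-n}$ for $t\le1$ by ${\bf H}_1$ and ${\bf H}_4$. Holonomy near $x$ may make $Z_k$ much smaller than this bound. The second lemma says that this cannot happen for all $k$ comparable to $1/t$.

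\begin{lemm}
\label{lemm:power}
There is a $\kappa\in(0,1)$ such that for each $t\in(0,\kappa]$, some integer $k$ satisfies
$$\kappa\,\le\, kt\,\le\,\kappa^{-1}\qquad{\rm and}\qquad Z_k(t)\,\ge\,\kappa\,t^{-n}.$$
\end{lemm}

\begin{proof}
Let $\vartheta$ be the real connection form on the unit circle bundle of $L$, so that $d\vartheta=\pm\omega$ and $\vartheta$ has period $2\pi$ on the fibers. Give this bundle the metric
$$t^{-1}g\,+\,(t^{-1}\vartheta)^2 .$$
The form $d(t^{-1}\vartheta)$ is, up to sign, the K\"ahler form of $t^{-1}g$, and so it is parallel. By O'Neill's formulas (\cite{Besse}, Chapter 9), the Ricci tensor has no mixed part, equals $n/2$ in the fiber direction, and equals that of the base minus $\frac12\, t^{-1}g$ in horizontal directions. So $\Ric\ge-\frac12$.

Functions of weight $k$ under the circle action are sections of $L^k$, and the Laplacian acts on them as $t\Delta-\frac12k^2t^2$. The fibers have length $2\pi/t$. Applying ${\bf H}_2$ at a point over $x$, we get
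$$\sum_{k\in\ZZ}\,t\,e^{-k^2t^2/2}\;t^nZ_k(t)\,\ge\,2\pi\,c(n).$$
Since $t^nZ_k(t)\le A$, the terms with $|k|t<\kappa$ contribute at most $3\kappa A$, and those with $|k|t>\kappa^{-1}$ at most $2A\int_{\kappa^{-1}-1}^\infty e^{-y^2/2}dy$. For $\kappa$ small, the remaining terms add up to at least $\pi c(n)$. As $\sum_k t\,e^{-k^2t^2/2}\le4$, one of them has $t^nZ_k(t)\ge\pi c(n)/4$. We may take $k>0$ and $\kappa\le\pi c(n)/4$.
\end{proof}

Next fix $k\ge1$ and a unit vector in $L^k_x$. Let $s=s_t$ be the solution of $\partial_ts=\Delta s$ whose initial value is this vector times the Dirac mass at $x$. Then
$$|s_t|\,\le\, H\qquad{\rm and}\qquad\|s_t\|^2\,=\,Z_k(2t).$$
On $\CC^n$, Mehler's formula shows that $s$ is a Gaussian and that the following form vanishes identically:
$$\zeta\,=\,m(t)\,\dbar s\,-\,t\,s\,\dbar u,\qquad{\rm where}\quad m(t)=\frac{e^{kt}-1}{k}.$$
The third lemma shows that in general $\zeta$ is controlled by $E$, uniformly in $k$.

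\begin{lemm}
\label{lemm:mehler}
If \eqref{eq:good} holds, then $\int_M|\zeta|\le\sqrt{\epsilon T}$ at time $T$.
\end{lemm}

\begin{proof}
The section $q=s/H$ satisfies $|q|\le1$ and $(\partial_t-\Delta)q=\nabla_{\nabla u}\,q$. It follows that $\frac{d}{dt}\int|q|^2H=-\int|\nabla q|^2H$, and hence
\begin{equation}
\label{eq:q}
\int_0^T\!\!\int_M|\nabla q|^2H\,dt\,\le\,1 .
\end{equation}

Consider the operator ${\cal P}=\partial_t-\Delta+\frac12\Ric$ on $1$-forms. It preserves types, and ${\cal P}(dH)=0$. Using an orthonormal frame and $\nabla^2H=H(\nabla^2u+du\otimes du)$, we compute
$${\cal P}(q\,dH)\,=\,(\nabla_{\nabla u}\,q)\,dH-\sum_j\nabla_jq\;\nabla_j\,dH\,=\,-H\,\nabla^2u\,(\nabla q,\cdot).$$
Since $t\nabla^2u=E-g$, this gives
$${\cal P}(t\,q\,dH)\,=\,q\,dH+H\nabla q-H\,E(\nabla q,\cdot)\,=\,\nabla s-H\,E(\nabla q,\cdot).$$
On the other hand, ${\cal P}(\dbar s)=-k\,\dbar s$ by \eqref{eq:weitz}, and $m'-km=1$. So ${\cal P}(m\,\dbar s)=\dbar s$. Subtracting the $(0,1)$-part of the previous identity, we obtain
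$${\cal P}\zeta\,=\,H\,E(\nabla q,\cdot)^{0,1}.$$
By ${\bf H}_4$, $\frac{d}{dt}\int|\zeta|\le\int|E|\,|\nabla q|\,H$. By \eqref{eq:good}, \eqref{eq:q} and the Cauchy-Schwarz inequality, the right side has integral at most $\sqrt{\epsilon T}$ over $(0,T)$.

It remains to check the initial value. We have $\zeta=(m-t)\,q\,\dbar H+m\,H\,\dbar q$, so
$$\int|\zeta|\,\le\,(m-t)\,I^{1/2}+m\left(\int|\nabla q|^2H\right)^{1/2}.$$
Here $m=t+O(t^2)$ and $I\le2n/t$. By \eqref{eq:q}, the right side tends to $0$ along a sequence of times $t\to0$.
\end{proof}

\section{Partial $C^0$-estimate}
\label{sec:partial}

In this section, we prove Theorem \ref{th:partial}. We first record the usual upper bounds.

\begin{lemm}
\label{lemm:sup}
Every $S\in H^0(M,L^k)$ satisfies $\sup_M(|S|+|\nabla S|)\le C_k\,\|S\|$.
\end{lemm}

\begin{proof}
We have $\Delta S=-\frac{nk}{2}S$ and $\|\nabla S\|^2=nk\|S\|^2$. By \eqref{eq:weitz} and ${\bf H}_4$, both $e^{-nkt/2}|S|$ and $e^{-(n+2)kt/2}|\nabla S|$ are subsolutions of the heat equation. Apply ${\bf H}_1$ at $t=1$.
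\end{proof}

\begin{proof}[Proof of Theorem \ref{th:partial}]
Fix $x\in M$. Let $\Lambda\ge1$ and $\epsilon>0$ be constants to be chosen, in this order. Take $T\le\kappa$ from Lemma \ref{lemm:time} with $b=\kappa$. Then take $k$ from Lemma \ref{lemm:power} with $t=T/\Lambda$, so that
\begin{equation}
\label{eq:kT}
\kappa\Lambda\,\le\, kT\,\le\,\kappa^{-1}\Lambda .
\end{equation}
We will show that $s=s_T$ is close to a holomorphic section. Put $Z=\|s\|^2=Z_k(2T)$. The constants $C_1,C_2,C_3$ below do not depend on $\Lambda$ or $\epsilon$.

First we bound $Z$ from below. Since $Z_k(t)\ge\kappa t^{-n}$ and $Z_k(t/2)\le2^nA\,t^{-n}$, log-convexity gives
\begin{equation}
\label{eq:Z}
Z\,\ge\,Z_k(t)\left(\frac{Z_k(t)}{Z_k(t/2)}\right)^{4\Lambda-2}\,\ge\,e^{-C_1\Lambda}\,T^{-n}.
\end{equation}

Next we estimate $s\,\dbar u$ at time $T$. On $[T/2,T]$ we have $H\le A':=2^nA\,T^{-n}$. So ${\bf H}_3$ gives $T|\dbar u|^2\le2\log(A'/H)\le2\log(A'/|s|)$. We apply Jensen's inequality to the probability density $|s|^2/Z$, and use $\int|s|\le1$ and \eqref{eq:Z}, to get
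\begin{equation}
\label{eq:moment}
T\,\|s\,\dbar u\|^2\,\le\,2\int|s|^2\log\frac{A'}{|s|}\,\le\,2Z\log\frac{A'}{Z}\,\le\, C_2\,\Lambda\,Z .
\end{equation}

We also need a crude pointwise bound on $\dbar s$. By \eqref{eq:weitz} and ${\bf H}_4$, its norm is a subsolution of the heat equation. Using ${\bf H}_1$ and then the spectral theorem, we have
\begin{equation}
\label{eq:crude}
\sup_M|\dbar s_T|\,\le\, C\,T^{-\frac n2}\,\|\dbar s_{T/2}\|\,\le\, C\,T^{-\frac{n+1}{2}}\,\|s_{T/4}\|\,\le\, C\,T^{-n-\frac12}.
\end{equation}

Now write
$$\dbar s\,=\,\gamma\,s\,\dbar u+\frac{\zeta}{m(T)},\qquad{\rm where}\quad\gamma=\frac{T}{m(T)}=\frac{kT}{e^{kT}-1}\le 1 .$$
Pairing this with $\dbar s$ and using the Cauchy-Schwarz inequality, we find
$$\|\dbar s\|^2\,\le\,\gamma^2\,\|s\,\dbar u\|^2+\frac2T\,\sup_M|\dbar s|\int_M|\zeta| .$$
By Lemma \ref{lemm:mehler}, \eqref{eq:Z}, \eqref{eq:moment} and \eqref{eq:crude}, it follows that
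$$T\,\|\dbar s\|^2\,\le\,\left(C_2\,\gamma^2\Lambda+C_3\sqrt\epsilon\;e^{C_1\Lambda}\right)Z .$$
By \eqref{eq:kT}, $\gamma\le\kappa\Lambda/(e^{\kappa\Lambda}-1)$. We may therefore fix $\Lambda\ge2/\kappa$ so large that the first term in the bracket is at most $\frac12$. We then fix $\epsilon$ so small that the same holds for the second. Now \eqref{eq:horm} gives
$$\|s-\Pi s\|^2\,\le\,\frac{Z}{kT}\,\le\,\frac Z2 .$$
The operator $e^{T\Delta}$ commutes with $\Pi$ and acts on holomorphic sections by $e^{-nkT/2}$. Hence $\|\Pi s\|^2=e^{-nkT}\rho_{\omega,k}(x)$, and we conclude
$$\rho_{\omega,k}(x)\,\ge\,\frac Z2\,\ge\,\frac12\,e^{-C_1\Lambda}.$$

By \eqref{eq:kT} and the lower bound on $T$, we have $k\le k_0$ for an integer $k_0=k_0(n,v)$. Put $\ell_0=k_0!$ and let $\ell$ be a multiple of $\ell_0$. Choose $S\in H^0(M,L^k)$ with $\|S\|=1$ and $|S(x)|^2=\rho_{\omega,k}(x)$. The norm of $S^{\ell/k}$ at $x$ is bounded from below, and its $L^2$-norm is bounded from above by Lemma \ref{lemm:sup}. This proves the theorem.
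\end{proof}

\section{Smooth convergence}
\label{sec:conv}

From now on, $M$ is a Fano manifold and $L=K_M^{-1}$. In this section, we prove Theorem \ref{th:limit}.

Fix $\ell_*$ such that $L^{\ell_*}$ is very ample and its sections generate $\bigoplus_jH^0(M,L^{j\ell_*})$. Choose a basis $\{\sigma_a\}$ of these sections and put
$$\alpha\,=\,\ell_*^{-1}\,\ddbar\log\sum_a|\sigma_a|^2 .$$
For any multiple $\ell$ of $\ell_*$, expanding $(\sum|\sigma_a|^2)^{\ell/\ell_*}$ gives a tuple $\bp$ of sections which {\it spans} $H^0(M,L^\ell)$ and satisfies $\ell\,\alpha=\ddbar\log|\bp|^2$.

Let $\omega_i$ ($i\ge 1$) solve \eqref{eq:path} with parameters $\mu_i\to\mu>0$, and give $L$ Hermitian metrics with curvature $\omega_i$. We may assume $\Ric(\omega_i)\ge\frac{\mu}{2}\,\omega_i$. The volume is fixed and the diameter is bounded by Myers' theorem. By volume comparison, the last two sections apply with constants independent of $i$. In addition, ${\bf H}_2$ gives $H_1\ge c>0$, and ${\bf H}_1$ implies (\cite{Va}) the uniform Sobolev inequality
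\begin{equation}
\label{eq:sob}
\left(\int|f|^{\frac{2(n+1)}{n}}\right)^{\frac{n}{n+1}}\,\le\, C\int\left(|\nabla f|^2+|f|^2\right).
\end{equation}
We may assume that $\ell_*$ divides $\ell_0$, and we pass to subsequences without comment.

We first construct $M_\infty$ from its coordinate ring. For each $i$ and $j$, an orthonormal basis with respect to $\omega_i$ identifies $H^0(M,L^{j\ell_0})$ with a fixed Hermitian space $R_j$. By Lemma \ref{lemm:sup}, the multiplication maps $R_j\otimes R_{j'}\to R_{j+j'}$ are bounded independently of $i$. We may assume that they all converge. Their limits make $R=\bigoplus_jR_j$ a commutative graded algebra.

\begin{lemm}
\label{lemm:ring}
The algebra $R$ is an integral domain, and $R_j=R_1R_{j-1}$ for all large $j$.\footnote{That the partial $C^0$-estimate yields effective finite generation is known from \cite{Li12}, where Skoda's division theorem is used; see also \cite{DS}.}
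\end{lemm}

\begin{proof}
Let $S\in H^0(M,L^k)$ have unit norm with respect to $\omega_i$, and put $f=\log|S|^2-\sup\log|S|^2\le0$. Since $\Delta f\ge-nk$, at a maximum point $y$ we have
$$0\,=\,f(y)\,\le\,\int H_1(y,\cdot)\,f+nk\,\le\, c\int f+nk .$$
As $\sup|S|^2\ge\Vol(M)^{-1}$, this gives $\int\log|S|^2\ge-C_k$. If $S'$ is a second section of unit norm, Jensen's inequality now bounds $\|SS'\|$ from below, independently of $i$. So $R$ has no zero divisors.

Next let $\{S_a\}$ be the orthonormal basis of $H^0(M,L^{\ell_0})$, and let $S_a^*$ be the metric dual of $S_a$. For $S\in H^0(M,L^{j\ell_0})$, the smooth sections $Q_a=S\,S_a^*/\rho_{\omega_i,\ell_0}$ of $L^{(j-1)\ell_0}$ satisfy $\sum Q_aS_a=S$. By Theorem \ref{th:partial} and Lemma \ref{lemm:sup}, $|Q_a|+|\dbar Q_a|\le C|S|$, where $C$ is independent of $i$ and $j$. So $\|\Pi Q_a\|\le C\|S\|$, and \eqref{eq:horm} gives
$$\Big\|S-\sum_a(\Pi Q_a)\,S_a\Big\|\,\le\,\frac{C}{\sqrt{j-1}}\,\|S\|\,\le\,\frac12\,\|S\|$$
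for $j$ large. Letting $i\to\infty$, we see that every $S\in R_j$ lies within $\frac12\|S\|$ of the subspace $R_1R_{j-1}$. Hence this subspace has no orthogonal complement.
\end{proof}

Fix any large $j$, and put $\ell=j\ell_0$ and $V=R_j$. We regard $V$ as the space of linear forms on $\CC^{N+1}$, with orthonormal basis $z_0,\dots,z_N$. By Lemma \ref{lemm:ring}, $V$ generates $\bigoplus_dR_{dj}$. So this ring is the homogeneous coordinate ring of a reduced and irreducible variety $M_\infty\subset\CC P^N$ which lies in no hyperplane.

Let $M_i\subset\CC P^N$ be the image of $M$ under the $i$-th orthonormal basis. For each $d$, the surjections ${\rm Sym}^dV\to R_{dj}$ defined by $M_i$ converge to the surjection defined by $M_\infty$. Hence their kernels converge, which means that $M_i\to M_\infty$ in the Hilbert scheme. The universal family is flat, and so it is smooth along the regular part $\reg$. Near any point of $\reg$, the $M_i$ are therefore graphs converging smoothly to $M_\infty$. We use this to transplant compactly supported functions and sections from $\reg$ to $M_i$.

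We now turn to the metrics. By a {\it weight} we mean a function $\varphi$ on the affine cone over a variety in $\CC P^N$ such that $\varphi(\lambda z)=\varphi(z)+\ell^{-1}\log|\lambda|^2$. It defines the norm $|S|^2=|S(z)|^2e^{-d\ell\varphi}$ on $\cO(d)$, and the form $\ddbar\varphi$ descends to the variety.

View $\bp$ as a tuple of linear forms by means of the embedding $M_i$, and scale it to a unit vector $\bp_i\in V^r$. We may assume $\bp_i\to\bp_\infty=(p_1,\dots,p_r)\neq0$. Consider the weights
$$\varphi_0=\ell^{-1}\log|z|^2,\qquad\varphi_i=\varphi_0-\ell^{-1}\log\rho_{\omega_i,\ell},\qquad\psi_i=\ell^{-1}\log|\bp_i|^2,$$
and put $\omega_0=\ddbar\varphi_0$. On $M_i$ we have $\ddbar\varphi_i=\omega_i$ and $\ddbar\psi_i=\alpha$. By Theorem \ref{th:partial} and Lemma \ref{lemm:sup},
\begin{equation}
\label{eq:bounds}
|\varphi_i-\varphi_0|+|\nabla(\varphi_i-\varphi_0)|_{\omega_i}\le C,\qquad\omega_0\le C\,\omega_i,\qquad\psi_i\le\varphi_0 .
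\end{equation}

The isomorphism $\cO(-1)|_{M_i}\cong K_{M_i}^{\ell}$ assigns to each non-zero point $z$ of the cone a volume element $\nu_i(z)$ at $[z]$, with $\nu_i(\lambda z)=|\lambda|^{2/\ell}\nu_i(z)$. For any weight $\varphi$, $e^{-\varphi}\nu_i$ is then a volume form with Ricci form $\ddbar\varphi$. After scaling the isomorphism by a constant, \eqref{eq:path} becomes
\begin{equation}
\label{eq:MAi}
\omega_i^n\,=\,e^{-\mu_i\varphi_i-(1-\mu_i)\psi_i}\,\nu_i .
\end{equation}
Put $\psi=\ell^{-1}\log|\bp_\infty|^2$ and $\Omega=\reg\setminus\{\bp_\infty=0\}$. This set is Zariski open and dense in $M_\infty$.

\begin{lemm}
\label{lemm:smooth}
The scaled isomorphisms converge to an isomorphism $\cO(-1)\cong K^\ell$ over $\reg$, with associated volume element $\nu$. The weights $\varphi_i$ converge smoothly over $\Omega$ to a weight $\varphi$, and $\omega=\ddbar\varphi$ is a K\"ahler metric of finite volume on $\Omega$ satisfying
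\begin{equation}
\label{eq:MA}
\omega^n\,=\,e^{-\mu\varphi-(1-\mu)\psi}\,\nu .
\end{equation}
\end{lemm}

\begin{proof}
Work in an affine chart, over a coordinate ball of $\reg$ on which the $M_i$ are graphs. There $\nu_i$ is $|f_i|^{2/\ell}$ times the Euclidean volume form, where $f_i$ is the nowhere vanishing holomorphic function that represents the isomorphism. Since $\varphi_i,\psi_i\le C$, equation \eqref{eq:MAi} bounds $\int|f_i|^{2/\ell}$. So the $f_i$ are locally bounded. At a point where $\bp_\infty\ne0$, \eqref{eq:MAi} and $\omega_0\le C\omega_i$ bound $|f_i|$ from below. By the theorems of Montel and Hurwitz, the $f_i$ converge to a nowhere vanishing function. This proves the first assertion.

Over a compact subset of $\Omega$, the right side of \eqref{eq:MAi} is now bounded. Together with $\omega_0\le C\omega_i$, this gives a two-sided bound on $\omega_i$. So $\varphi_i$ is locally bounded in $C^{1,\beta}$, and the right side is bounded in $C^\beta$, for $\beta<1$. We apply the Evans-Krylov estimate in the form of \cite{Wa}: a bounded plurisubharmonic function with bounded Laplacian, whose complex Hessian has positive H\"older continuous determinant, satisfies an interior $C^{2,\beta}$-estimate. The Schauder estimates then bound all derivatives. The volume is finite by Fatou's lemma.
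\end{proof}

From now on, norms and integrals on $\Omega$ refer to $\omega$ and $\varphi$. The bounds \eqref{eq:bounds} pass to the limit. So does \eqref{eq:sob}, for compactly supported functions. By Lemma \ref{lemm:sup}, $|S|$ and $|\nabla S|$ are bounded on $\Omega$ for each $S\in V$.

The next lemma is all we need to know about the singularities of $\omega$.

\begin{lemm}
\label{lemm:cut}
Let $U\subset\Omega$ be non-empty and Zariski open. There are $\chi_\epsilon\in C_c^\infty(U)$ with $0\le\chi_\epsilon\le1$ such that $\chi_\epsilon\to1$ almost everywhere and $\|\nabla\chi_\epsilon\|\to0$ as $\epsilon\to0$.
\end{lemm}

\begin{proof}
Choose a homogeneous polynomial $P$ of degree $d$ which vanishes on $M_\infty\setminus U$ but not on $M_\infty$. Its pointwise norm is bounded. For suitable $C$, the function $b=C-\log|P|^2$ is non-negative and proper on $U\setminus\{P=0\}$, and $\Delta b=nd\ell$. Therefore
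$$\int_{\{b<2/\epsilon\}}|\nabla b|^2\,=\,2\int\left(2/\epsilon-b\right)_+\Delta b\,\le\,\frac C\epsilon .$$
Put $\chi_\epsilon=\chi(\epsilon b)$, where $\chi$ is a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\|\nabla\chi_\epsilon\|^2\le C\epsilon$.
\end{proof}

Consequently, Stokes' formula $\int_\Omega d\eta=0$ holds for every smooth $(2n-1)$-form $\eta\in L^2$ with $d\eta\in L^1$. Also, if a smooth function $f$ and its Laplacian are bounded on $\Omega$, then testing $\Delta f$ against $\chi_\epsilon^2\bar f$ shows $\nabla f\in L^2$. Hence
\begin{equation}
\label{eq:parts}
\int_\Omega\Delta f=0\qquad{\rm and}\qquad\|\dbar f\|^2=-\int_\Omega\bar f\,\Delta f .
\end{equation}

The following completes the proof of Theorem \ref{th:limit}. The use of the $L^2$-estimate for this purpose comes from \cite{DS}.

\begin{lemm}
\label{lemm:normal}
The variety $M_\infty$ is normal, and every $L^2$ holomorphic section of $\cO(1)$ on $\Omega$ belongs to $V$.
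\end{lemm}

\begin{proof}
Let $S$ be a bounded holomorphic section of $\cO(d)$ on $\Omega$, where $d\ge1$. Transplant $\chi_\epsilon S$ to $M_i$ and project it onto the holomorphic sections. The projections are bounded in $L^2$. Since the surjections ${\rm Sym}^dV\to R_{dj}$ converge to a surjection, they are represented by polynomials with bounded coefficients. By \eqref{eq:horm}, a limit $P_\epsilon$ of these polynomials satisfies
$$\|P_\epsilon-\chi_\epsilon S\|\,\le\,\|S\,\dbar\chi_\epsilon\|\,\longrightarrow\,0\qquad(\epsilon\to0).$$
The polynomials of degree $d$ form a finite dimensional, hence closed, subspace of $L^2$. So $S$ is a polynomial.

This applies to all sections of the pull-back of $\cO(d)$ to the normalization of $M_\infty$, for all $d\ge 1$. Hence the normalization is an isomorphism, and $H^0(M_\infty,\cO(1))=V$. Finally, by \eqref{eq:bounds}, an $L^2$ holomorphic section on $\Omega$ is also square integrable for $\omega_0$ and $\varphi_0$. So it extends to $\reg$ by the $L^2$ Riemann extension theorem, and then to $M_\infty$ by normality.
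\end{proof}

\section{An extension of Matsushima's theorem}
\label{sec:mats}

We keep the notation of the last section. Each $B\in{\rm End}(V)$ is a linear vector field of type $(1,0)$ on $\CC^{N+1}$. Its flow $F_\tau$ ($\tau\in\CC$) satisfies $S\circ F_\tau=e^{\tau B}S$ for $S\in V$. Let $\fa$ consist of those $B$ which are tangent to the cone over $M_\infty$, and put
$$\fg\,=\,\begin{cases}\ \fa&\text{if }\mu=1,\\ \ \{B\in\fa\,:\,B\bp_\infty\in\CC\,\bp_\infty\}&\text{if }\mu<1.\end{cases}$$

\begin{theo}
\label{th:red}
The Lie algebra $\fg$ is closed under taking adjoints with respect to the $L^2(\Omega)$ inner product on $V$.
\end{theo}

Reductivity in this setting is known from \cite{CDS}, \cite{BBEGZ} and \cite{DaSz}, where it is deduced from Berndtsson's theorem \cite{Bern}. We return instead to the argument of Matsushima \cite{Ma}, as was proposed in \cite{T15}.\footnote{For conic metrics on a smooth manifold, that argument is carried out in \cite{LZ}.} The difficulty is to show that the Hamiltonians are bounded. We do this by applying Moser iteration to finite differences, which are bounded to begin with.

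For $B\in\fa$, let $X$ be the induced vector field on $M_\infty$. The derivative $\theta=B\varphi$ is a function on $\Omega$, and direct computation gives
\begin{equation}
\label{eq:ham}
BS=\nabla_XS+\ell\,\theta S\quad(S\in V),\qquad i_X\omega=\sqrt{-1}\,\dbar\theta,\qquad L_X\omega^n=(\Delta\theta)\,\omega^n .
\end{equation}
The flow acts on $\cO(-1)\cong K^\ell$ over $\reg$ in two ways, linearly and by its differential. Their ratio is a holomorphic function on $\reg$, which is constant by normality. Hence $F_\tau^*\nu=|e^{c\tau}|^2\,\nu$ for a constant $c=c(B)$. Differentiating \eqref{eq:MA} along the flow, we obtain
\begin{equation}
\label{eq:eigen}
\Delta\theta\,=\,c(B)-\mu\,\theta-(1-\mu)\,B\psi\qquad{\rm on}~\Omega .
\end{equation}
If $B\in\fg$, then $(1-\mu)B\psi$ is constant. Adding a scalar $b$ to $B$ adds $b/\ell$ to each of $c(B)$, $\theta$ and $B\psi$. Since $\mu>0$, we can thus {\it normalize} $B$ so that $c(B)=(1-\mu)B\psi$. Then $\Delta\theta=-\mu\theta$.

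\begin{lemm}
\label{lemm:bdd}
If $B\in\fg$, then $\theta$ is bounded on $\Omega$.
\end{lemm}

\begin{proof}
We may assume that $B$ is normalized. The function $w_\tau=\varphi\circ F_\tau-\varphi$ is smooth on the Zariski open set $U_\tau=\Omega\cap F_\tau^{-1}(\Omega)$, and it is bounded by \eqref{eq:bounds}. By \eqref{eq:MA} and the normalization,
$$(\omega+\ddbar w_\tau)^n\,=\,F_\tau^*\omega^n\,=\,e^{-\mu w_\tau}\,\omega^n .$$
The arithmetic-geometric mean inequality gives $n+\Delta w_\tau\ge ne^{-\mu w_\tau/n}$, so $\Delta w_\tau\ge-\mu w_\tau$.

Put $w=\max(w_\tau,0)$ and test this inequality against $\chi_\epsilon^2\,w^{2\beta-1}$, where $\beta\ge1$ and $\chi_\epsilon$ is given by Lemma \ref{lemm:cut} for $U_\tau$. Since $w$ is bounded, we get
$$\limsup_{\epsilon\to0}\,\|\nabla(\chi_\epsilon w^\beta)\|^2\,\le\, C\beta\,\|w^\beta\|^2 .$$
By \eqref{eq:sob} and Moser iteration, $\sup w_\tau\le C\|w_\tau\|$, where $C$ is independent of $\tau$. Since $-w_\tau=w_{-\tau}\circ F_\tau$, it follows that
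$$\sup|w_\tau|\,=\,\sup|w_{-\tau}|\,\le\, C\max\left(\|w_\tau\|,\|w_{-\tau}\|\right).$$
Choose a compact set $K\subset\Omega$ with $C\,\Vol(\Omega\setminus K)^{1/2}\le\frac12$. As $\varphi$ is smooth over $\Omega$, we have $|w_{\pm\tau}|\le C_K|\tau|$ on $K$ for small $\tau$. Hence
$$\sup|w_\tau|\,\le\, C'|\tau|+\tfrac12\sup|w_\tau| .$$
So $|w_\tau|\le2C'|\tau|$, and $\theta=\partial w_\tau/\partial\tau|_{\tau=0}$ is bounded.
\end{proof}

\begin{lemm}
\label{lemm:toeplitz}
Let $f$ be a bounded smooth complex function on $\Omega$ with $\Delta f=-\mu f$, and put $Y=g^{a\bar b}f_{\bar b}\,\partial_a$. Then $D_fS=\nabla_YS+\ell fS$ defines an element $D_f\in\fa$ with $D_f\varphi=f$. Its adjoint is $D_{\bar f}$.
\end{lemm}

\begin{proof}
We first show that $Y$ is holomorphic, by applying the Bochner formula on the smooth manifolds $M_i$. By \eqref{eq:parts}, $\int f=0$ and $\|\dbar f\|^2=\mu\|f\|^2$. Also $\chi_\epsilon f\to f$ in $W^{1,2}$. Transplanting $\chi_{\epsilon_i}f$, with $\epsilon_i\to0$ slowly enough, we get functions $f_i$ on $M_i$ such that
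$$\int f_i\to0,\qquad\|f_i\|^2\to\|f\|^2,\qquad\|\dbar f_i\|^2\to\mu\|f\|^2 .$$
Solve $-\Delta w_i=\mu\,(f_i-c_i)$ on $M_i$, where $c_i\to0$ is the mean of $f_i$. Then
$$\|\Delta w_i\|^2\to\mu^2\|f\|^2\qquad{\rm and}\qquad(\dbar w_i,\dbar f_i)\to\mu\|f\|^2 .$$
By \eqref{eq:BK} with $k=0$ and $\Ric(\omega_i)\ge\mu_i\omega_i$,
$$\|\nabla^{0,1}\dbar w_i\|^2+\mu_i\|\dbar(w_i-f_i)\|^2\,\le\,\|\Delta w_i\|^2-2\mu_i\,{\rm Re}\,(\dbar w_i,\dbar f_i)+\mu_i\|\dbar f_i\|^2 .$$
The right side tends to $0$. So $\dbar w_i\to\dbar f$ in $L^2$ on compact subsets of $\Omega$, and $\nabla^{0,1}\dbar f=0$. This says that $Y$ is holomorphic.

For $S\in V$, commuting derivatives now gives $\dbar(\nabla_YS)=-\ell\,S\,\dbar f$, so $D_fS$ is holomorphic on $\Omega$. It lies in $L^2$, because $Y\in L^2$ while $f$, $S$ and $\nabla S$ are bounded. By Lemma \ref{lemm:normal}, $D_fS\in V$.

The first order operator $\nabla_Y+\ell f$ on $\cO(1)$ is differentiation along a vector field on the cone over $\Omega$. This field acts on the coordinates $z_a$ as the linear field $D_f$ does, so the two coincide. Hence $D_f\in\fa$, and $D_f\varphi=f$ by \eqref{eq:ham}.

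Finally, for $S,S'\in V$, the divergence of the $L^2$ vector field $\langle S,S'\rangle Y$ is the integrable function $\langle\nabla_YS,S'\rangle-\mu f\langle S,S'\rangle$. By Stokes' formula,
$$(D_fS,S')\,=\,(\ell+\mu)\int_\Omega f\,\langle S,S'\rangle .$$
The same holds for $\bar f$, and therefore $D_f^*=D_{\bar f}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:red}]
Since $\fg$ contains the scalars, it suffices to consider a normalized $B\in\fg$. By \eqref{eq:ham} and the two lemmas, $B=D_\theta$ and $B^*=D_{\bar\theta}\in\fa$. This finishes the proof if $\mu=1$.

If $\mu<1$, apply \eqref{eq:eigen} to $B^*$. Since $\Delta\bar\theta=-\mu\bar\theta$, we find that $B^*\psi$ is a constant, say $\lambda/\ell$. That is,
$$\sum_a\,(B^*p_a-\lambda p_a)\,\overline{p_a}\,=\,0$$
on the cone over $\Omega$. After a unitary change of the tuple, we may assume that the non-zero $p_a$ are linearly independent. They remain so on the cone, because $M_\infty$ lies in no hyperplane. Polarizing the identity then gives $B^*p_a=\lambda p_a$ for all $a$. So $B^*\in\fg$.
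\end{proof}

\section{Proving Theorem \ref{th:main}}
\label{sec:proof}

We begin with the definition of K-stability. Let $M_0\subset\CC P^N$ be a normal variety with $\cO(1)\cong K^{-\ell}$ on its regular part. Let $\omega_0$ be $\ell^{-1}$ times a Fubini-Study form, and let $X$ be a holomorphic vector field on $\CC P^N$ tangent to $M_0$. The generalized Futaki invariant of Ding-Tian \cite{DT} is
$$f_{M_0}(X)\,=\,\int_{M_0^{\rm reg}}X(h)\,\omega_0^n,\qquad{\rm where}\quad\Ric(\omega_0)-\omega_0=\ddbar h .$$
It does not depend on the Fubini-Study form.

Suppose that $M$ is embedded in $\CC P^N$ by a basis of $H^0(M,K_M^{-\ell})$ and that $\sigma:\CC^*\to G={\rm SL}(N+1,\CC)$ is an algebraic one-parameter subgroup. Put $M_0=\lim_{t\to0}\sigma(t)M$. Let $X$ be the holomorphic vector field whose flow, for real times $s$, is $\sigma(e^{-s})$.

\begin{defi}[\cite{T97}, \cite{T15}]
\label{defi:K}
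The manifold $M$ is K-stable if the following holds for all sufficiently large $\ell$. For every such embedding and every $\sigma$ with $M_0$ normal, $f_{M_0}(X)\ge0$, and equality holds only if $M_0$ is biholomorphic to $M$.
\end{defi}

The Futaki invariant of the limit $M_\infty$ can be read off from \eqref{eq:eigen}.\footnote{Compare the formula for the twisted Futaki invariant in \cite{DaSz}, Section 2.}

\begin{lemm}
\label{lemm:futaki}
Let $\varphi_0=\ell^{-1}\log|z|^2$ for any Hermitian norm on $\CC^{N+1}$, and let $\omega_0=\ddbar\varphi_0$. If $B\in\fg$ and $\theta_0=B\varphi_0$, then
$$f_{M_\infty}(X)\,=\,(1-\mu)\int_{\Omega}\left(B\psi-\theta_0\right)\omega_0^n .$$
\end{lemm}

\begin{proof}
Changing the Hermitian norm changes $\varphi_0$ by a smooth function on $\CC P^N$. So the first two bounds of \eqref{eq:bounds} still hold for $\varphi$ and $\varphi_0$.

We may define $h$ by $\omega_0^n=e^{-h-\varphi_0}\nu$. Differentiating along the flow gives
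$$(c(B)-\theta_0-X(h))\,\omega_0^n\,=\,L_X\omega_0^n\,=\,n\,\ddbar\theta_0\wedge\omega_0^{n-1}.$$
The right side is the differential of a smooth form on $\CC P^N$, so its integral over $M_\infty$ vanishes. Hence
\begin{equation}
\label{eq:fut}
f_{M_\infty}(X)\,=\,\int_\Omega\left(c(B)-\theta_0\right)\omega_0^n .
\end{equation}

Next put $w=\varphi-\varphi_0$. For $r\in[0,1]$, let $\omega_{(r)}=(1-r)\omega_0+r\omega$ and $\theta_{(r)}=(1-r)\theta_0+r\theta$. Since $\theta-\theta_0=X(w)$ and $i_X\omega_{(r)}=\sqrt{-1}\,\dbar\theta_{(r)}$, we have
$$\frac{d}{dr}\left(\theta_{(r)}\,\omega_{(r)}^n\right)\,=\,-n\,d\left(\theta_{(r)}\,\sqrt{-1}\,\partial w\wedge\omega_{(r)}^{n-1}\right).$$
By \eqref{eq:bounds} and Lemma \ref{lemm:bdd}, both the left side and the form in the last bracket are bounded with respect to $\omega$. So Stokes' formula on $\Omega$ gives $\int\theta\,\omega^n=\int\theta_0\,\omega_0^n$. Taking $B$ to be a scalar, we also get $\int\omega^n=\int\omega_0^n$. Integrating \eqref{eq:eigen} and using \eqref{eq:parts}, we find
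$$\int_\Omega c(B)\,\omega_0^n\,=\,\int_\Omega\left(\mu\,\theta_0+(1-\mu)\,B\psi\right)\omega_0^n .$$
Substituting this into \eqref{eq:fut} proves the lemma.
\end{proof}

We also need the following consequence of Luna's slice argument, which was brought into this subject by Donaldson \cite{Do}. A proof is given in the appendix.

\begin{lemm}
\label{lemm:slice}
Let $G$ act linearly on a projective space, and let $y$ lie in the closure of an orbit $Gx$. If the stabilizer $\Gamma$ of $y$ is reductive, there are $x'\in Gx$ and an algebraic homomorphism $\sigma:\CC^*\to\Gamma$, possibly trivial, with $\lim_{t\to0}\sigma(t)x'=y$.
\end{lemm}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\mu\in(0,1]$ be the supremum of those $\mu'$ such that \eqref{eq:path} is solvable for all parameters in $[0,\mu']$. Choose solutions $\omega_i$ with parameters $\mu_i$ increasing to $\mu$. Apply Section \ref{sec:conv}, with $\ell$ so large that Definition \ref{defi:K} applies. Put
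$$x_i=([M_i],[\bp_i]),\quad y=([M_\infty],[\bp_\infty])\qquad{\rm if}~\mu<1,$$
and $x_i=[M_i]$, $y=[M_\infty]$ if $\mu=1$. These are points of the product of the Hilbert scheme with ${\mathbb P}(V^r)$, or of the Hilbert scheme itself. Both spaces embed $G$-equivariantly in a projective space.

The points $x_i$ lie in one $G$-orbit and converge to $y$. The Lie algebra of the stabilizer $\Gamma$ of $y$ is the traceless part of $\fg$. By Theorem \ref{th:red}, the orthogonal complement of any $\fg$-invariant subspace of $V$ is invariant. So the identity component of $\Gamma$ has a faithful semisimple representation, and $\Gamma$ is reductive.

Let $x'$ and $\sigma$ be given by Lemma \ref{lemm:slice}. Then $M_\infty=\lim_{t\to0}\sigma(t)M'$, where $M'$ is an embedding of $M$ by a basis of $H^0(M,K_M^{-\ell})$. Write $\sigma(e^{-s})=F_s$, the flow of a traceless $B\in\fg$. Choose coordinates with $Bz_a=\lambda_az_a$, where $\lambda_a\in\ZZ$. Since $M_\infty$ is normal, K-stability gives $f_{M_\infty}(X)\ge0$.

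\vskip 0.1in
Suppose first that $\mu<1$, and write $x'=([M'],[\bp'])$. The flow carries $\bp'$ to $\bp'\circ F_{-s}=e^{-sB}\bp'$. Since $\bp'$ spans $V$, the components of the projective limit $\bp_\infty$ lie in the eigenspace of the least eigenvalue $\lambda$ of $B$. So $B\psi=\lambda/\ell$, and Lemma \ref{lemm:futaki} gives
$$0\,\le\, f_{M_\infty}(X)\,=\,-\,\frac{1-\mu}{\ell}\int_\Omega\frac{\sum_a(\lambda_a-\lambda)\,|z_a|^2}{\sum_a|z_a|^2}\;\omega_0^n .$$
As $M_\infty$ lies in no hyperplane, all $\lambda_a$ equal $\lambda$. Hence $B=0$ and $y=x'$. This means that $M_\infty=M'$ and that $\bp_\infty$ is a multiple of $\bp'$. So $\Omega=M'\cong M$ and $\ddbar\psi=\alpha$. By \eqref{eq:MA}, $\omega$ is a smooth solution of \eqref{eq:path} with parameter $\mu$. By openness, the equation is solvable beyond $\mu$, which is a contradiction.

\vskip 0.1in
Therefore $\mu=1$. Now Lemma \ref{lemm:futaki} gives $f_{M_\infty}(X)=0$, and by K-stability $M_\infty$ is biholomorphic to $M$. In particular it is smooth. The bounded function $w=\varphi-\varphi_0$ extends from $\Omega$ to a bounded $\omega_0$-plurisubharmonic function on $M_\infty$, and \eqref{eq:MA} reads
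$$(\omega_0+\ddbar w)^n\,=\,e^{h-w}\,\omega_0^n .$$
The Monge-Amp\`ere measure of a bounded potential puts no mass on proper analytic subsets \cite{BT}, so this equation holds weakly on all of $M_\infty$. By the theorem of Sz\'ekelyhidi-Tosatti \cite{ST}, on a compact K\"ahler manifold every bounded $\omega_0$-plurisubharmonic weak solution of this equation, with $h$ smooth, is smooth. Hence $\omega$ extends to a K\"ahler-Einstein metric on $M_\infty\cong M$.
\end{proof}

\begin{rema}
By \eqref{eq:bounds} and \eqref{eq:MA}, the volume form $e^{-\varphi_0}\nu\le C\omega^n$ has finite mass, so $M_\infty$ has log terminal singularities. Thus the proof uses Definition \ref{defi:K} only for degenerations to ${\mathbb Q}$-Fano varieties.
\end{rema}

\section{Appendix: The proof of Lemma \ref{lemm:slice}}

We follow \cite{Do}. Let ${\mathbb P}(W)$ be the projective space, and let $y=[w]$. Since $\Gamma$ is reductive, the subspace $\CC w+{\rm Lie}(G)\,w$ has a $\Gamma$-invariant complement $W'$. The set
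$$\Sigma\,=\,\{[w+w']\,:\,w'\in W'\}$$
is $\Gamma$-invariant. It is equivariantly isomorphic to the representation ${\rm Hom}(\CC w,W')$, with $y$ as the origin. Moreover, $T_y{\mathbb P}(W)=T_y(Gy)\oplus T_y\Sigma$. So the map $G\times\Sigma\to{\mathbb P}(W)$ is a submersion at $(1,y)$, and $y$ lies in the closure of $Gx\cap\Sigma$.

Let $\Sigma^\circ$ consist of those $z\in\Sigma$ for which the infinitesimal action
$${\rm Lie}(G)/{\rm Lie}(\Gamma)\,\longrightarrow\, T_z{\mathbb P}(W)/T_z\Sigma$$
is injective. It is a $\Gamma$-invariant Zariski open neighborhood of $y$ in $\Sigma$. At each $z\in Gx\cap\Sigma^\circ$ we have $T_z(Gx)\cap T_z\Sigma=T_z(\Gamma z)$. So every $\Gamma$-orbit in the quasi-projective variety $Gx\cap\Sigma^\circ$ is open, and there are only finitely many of them. One of these orbits, say $\Gamma x'$, has $y$ in its closure.

Finally we apply the Hilbert-Mumford criterion \cite{Ke}: if the origin of a representation of a reductive group lies in the closure of the orbit of $x'$, then it is the limit of $x'$ under a one-parameter subgroup. Applied to the action of $\Gamma$ on $\Sigma$, this gives the required $\sigma$. \qed

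\end{document}
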